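\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\TT}{\mathbb T}
\newcommand{\FF}{\mathbb F}
\newcommand{\acts}{\curvearrowright}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\title[Smooth realization up to orbit equivalence]{Smooth realization up to orbit
equivalence and entropy of non--amenable group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve in the negative the smooth realization problem up to orbit equivalence. If an
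action of a countable non--amenable group has a non--trivial Bernoulli factor, then it is
not orbit equivalent to any $C^1$ or Lipschitz action, pseudogroup or foliation of finite
dimension. It follows that every free ergodic action of a non--amenable group which is orbit
equivalent to a smooth one has zero Rokhlin entropy, and that smooth dynamics never
generates a universal countable Borel equivalence relation. We also show that the action of
$\SL_n(\ZZ)$ on $\TT^n$ is not orbit equivalent to any $C^1$ system of dimension less
than $n$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Consider first a single ergodic automorphism $T$ of a non--atomic standard probability
space. The classical smooth realization problem asks whether $T$ is conjugate to a volume
preserving diffeomorphism of a compact manifold; see \cite[Problem 7.7]{FK}, and
\cite[Section 5.1]{Open} for a version up to Kakutani equivalence. The answer depends
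on the chosen notion of equivalence.
\begin{itemize}
\item Up to conjugacy there are obstructions. The entropy of $T$ has to be finite
\cite{Kush}, and the recent preprint \cite{OAI} gives a zero entropy example without a
$C^\infty$ model preserving a positive smooth density.
\item Up to orbit equivalence there are none. By Dye's theorem \cite{Dye}, $T$ has the same
orbits as an irrational rotation. Ornstein and Weiss \cite{OW} extended this to ergodic
actions of all countable amenable groups.
\end{itemize}
The subject of this paper is the second statement for arbitrary groups.

\smallskip
\noindent
\textbf{Problem.} Is every ergodic probability measure preserving (p.m.p.) action
$\Gamma\acts(X,\mu)$ of a countable group orbit equivalent to a smooth system?

\smallskip
We give the word ``smooth'' a very wide meaning. An equivalence relation on a manifold is
called a \emph{$C^1$ relation} if it is covered by the graphs of countably many locally
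defined $C^1$ maps. Orbit relations of countable groups of diffeomorphisms and holonomy
relations of foliations are of this kind. More generally, a \emph{H\"older relation} is
covered by countably many graphs of H\"older maps with a common exponent $\alpha>0$; see
Definition \ref{D:relations}. The manifold may be non--compact, the smooth action may be
non--free, and the measure may be singular.

Several special cases were understood before. For the Bernoulli shift of an ICC Kazhdan
group, any \emph{free} action with the same orbits is conjugate to it, by Popa's
superrigidity \cite{Popa}. If the group has an element of infinite order, this and
\cite{Kush} exclude essentially free smooth actions on compact manifolds. This argument does
not cover non--free actions or pseudogroups. It is also unavailable for free groups, whose
non--trivial Bernoulli shifts are all orbit equivalent \cite{BowenOE}. Hjorth \cite{Hjorth}
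proved that the Bernoulli shift of the free group $\FF_2$ cannot be reduced to a profinite
action, and the results of Conley and Miller \cite{CM} show that the orbit relation of
$\SL_2(\ZZ)\acts\TT^2$ is not universal among treeable relations. Realizations by
homeomorphisms are studied in \cite{FKSV}. We have not seen the Problem treated in the above
generality and know of no earlier counterexample.

In \cite[Section 4.6]{BowenEx}, Bowen asks for conditions on an action under which its
entropy is an invariant of orbit equivalence. He shows that weak compactness is such a
condition for non--amenable groups, since it forces zero entropy. We prove that smoothness
is another one. Our results are the following.

\medskip
\noindent
\textsl{1.~Non--existence of smooth models}. Let $\Gamma$ be non--amenable. If a
p.m.p.~action of $\Gamma$ has a non--trivial Bernoulli factor, then it admits no
countable--to--one homomorphism to a H\"older relation; see Theorem \ref{T:main}. Hence the
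Problem has a positive answer for all free ergodic actions of an infinite group $\Gamma$ if
and only if $\Gamma$ is amenable.

\smallskip
\noindent
\textsl{2.~Vanishing of entropy}. A free ergodic action of a non--amenable group which is
stably orbit equivalent to a H\"older relation has zero Rokhlin entropy; see Corollary
\ref{C:entropy}. No integrability condition is imposed on the orbit equivalence.

\smallskip
\noindent
\textsl{3.~A bound for H\"older exponents}. Both statements come from the inequality
$$
\alpha\le\rho(\nu)^2
$$
of Theorem \ref{T:exponent}. Here $\rho(\nu)$ is the spectral radius of a symmetric random
walk whose steps are piecewise $\alpha$--H\"older in some finite--dimensional model of an
action with a Bernoulli factor. So the exponents have to decay exponentially with the word
length. Example \ref{Ex:sharp} shows that exponential decay does occur.

\smallskip
\noindent
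\textsl{4.~The dimension of a smooth model}. For $n\ge2$, the action
$\SL_n(\ZZ)\acts\TT^n$ admits no countable--to--one homomorphism to a $C^1$ relation of
dimension less than $n$. For $n\ge3$ this holds for every non--trivial weakly mixing action
of a lattice in $\SL_n(\RR)$; see Theorem \ref{T:dimension}. For linear actions on smaller
tori as targets, non--reducibility goes back to Adams and Kechris \cite{AK}.

\smallskip
\noindent
\textsl{5.~Foliations and von Neumann algebras}. The leaf relation of a $C^1$ foliation is
never universal, and each codimension produces leaf relations which are not Borel reducible
to any of smaller codimension. The group factor of $(\ZZ/2\ZZ)\wr\FF_2$ is not stably
isomorphic to the von Neumann algebra of a H\"older relation. See Section \ref{S:appl}.

\medskip
The proof of the first result is a counting argument of Peierls type on the clusters of an
invariant percolation. It uses two known ideas: dense invariant percolations on
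non--amenable groups have large clusters \cite{BLPS}, and non--amenability allows one to
amplify the information carried by a partition, as in Bowen's proof that naive entropy is
zero or infinite (see \cite[Section 2.1]{Burton}). The second result also needs Seward's
factor theorem \cite{Seward}. The fourth one uses cocycle superrigidity \cite{ZimmerBook}
and adapts Zimmer's construction of almost invariant functions near the diagonal
\cite{Zimmer91} to piecewise defined maps and singular measures.

\smallskip
\noindent
\textit{List of notations}. The group $\Gamma$ is countable, and $\Gamma\acts(X,\mu)$ is a
Borel p.m.p.~action on a standard probability space. We freely replace $X$ by an invariant
conull Borel subset. For a finitely supported symmetric probability measure $\nu$ on
$\Gamma$, we write $\rho(\nu)$ for the norm of convolution by $\nu$ on $\ell^2(\Gamma)$. A
Bernoulli shift is \emph{non--trivial} if its base measure is not a point mass. A set is
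\emph{$r$--separated} if its distinct points have distance at least $r$.

\section{Finite--dimensional models of measure preserving actions}

\subsection{H\"older relations and $C^1$ relations}
A metric space is \emph{doubling} if for every $R>0$ there is a number $N(R)$ such that, for
all $r>0$, every $r$--separated subset of diameter at most $Rr$ has at most $N(R)$ points.
Subsets and finite unions of doubling sets are doubling. We call a complete separable metric
space $(Y,d)$ \emph{finite--dimensional} if it is a countable union of closed doubling
subsets. Closed subsets of $\RR^n$ and of $\mathbb Q_p^n$ are examples.

\begin{definition}\label{D:relations}
Let $E$ be a Borel equivalence relation on a Borel subset of $Y$.
\begin{enumerate}
\item Let $Y$ be finite--dimensional and $0<\alpha\le1$. We call $E$ a \emph{H\"older
relation of exponent $\alpha$} if it is contained in the union of the graphs of countably
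many maps $\varphi_j:D_j\to Y$, where $D_j\subseteq Y$ is Borel and
$d(\varphi_j(x),\varphi_j(y))\le L_j\,d(x,y)^\alpha$ on $D_j$ for some constant $L_j$.
\item Let $Y$ be a second countable $C^1$ manifold of dimension $q$. We call $E$ a
\emph{$C^1$ relation of dimension $q$} if it is contained in the union of the graphs of
countably many $C^1$ maps from open subsets of $Y$ to $Y$.
\end{enumerate}
\end{definition}

\noindent
Embedding $Y$ as a closed submanifold of a Euclidean space, we see that every $C^1$ relation
is a H\"older relation of exponent one.

\begin{example}\label{Ex:foliation}
The orbit relation of a countable group of $C^1$ diffeomorphisms is a $C^1$ relation. For a
group of locally Lipschitz homeomorphisms we get a H\"older relation of exponent one.

Next, take a $C^1$ foliation of codimension $q$ on a second countable manifold $M$, and let
$Y$ be the disjoint union of the transversals of a countable foliated atlas. Lying on the
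same leaf is a $C^1$ relation of dimension $q$ on $Y$, since there are only countably many
compositions of transverse coordinate changes. Projecting a point of $M$ to the transversal
of the first chart containing it, we get a Borel reduction of the leaf relation on $M$ to
this relation.
\end{example}

\subsection{Weak reductions and models}

\begin{definition}
A \emph{weak reduction} of $\Gamma\acts(X,\mu)$ to $E$ is a countable--to--one Borel map $f$,
defined on an invariant conull Borel set, such that $\bigl(f(x),f(\gamma x)\bigr)\in E$ for
all $x$ and $\gamma$.
\end{definition}

\begin{remark}\label{R:SOE}
Orbit equivalences and Borel reductions of the orbit relation give weak reductions. So do
stable orbit equivalences. Indeed, suppose that $B\subseteq X$ meets almost every orbit and
that $f_0$ embeds the orbit relation on $B$ into $E$. Enumerate $\Gamma$, let $\gamma_x$ be
the first element with $\gamma_xx\in B$, and put $f(x):=f_0(\gamma_xx)$.
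\end{remark}

A \emph{model} of the action in $Y$ is an identification of $X$ with a Borel subset of $Y$.
We then view $\mu$ as a measure on $Y$. An element $\gamma\in\Gamma$ is \emph{piecewise
$\alpha$--H\"older} if $X$ is a countable union of Borel sets on each of which $\gamma$ is
$\alpha$--H\"older. A model in $\RR^q\times\NN$ is a \emph{$C^1$ model of dimension $q$} if
for every $\gamma$ the set $X$ is a countable union of Borel sets $Z$, on each of which
$\gamma$ agrees with a $C^1$ map defined on an open neighbourhood of $Z$.

\begin{lemma}\label{L:model}
Let $f$ be a weak reduction of $\Gamma\acts(X,\mu)$ to $E$.
\begin{enumerate}
\item If $E$ is a H\"older relation of exponent $\alpha$, then the action has a model in a
finite--dimensional space in which every $\gamma\in\Gamma$ is piecewise $\alpha$--H\"older.
\item If $E$ is a $C^1$ relation of dimension $q$, then the action has a $C^1$ model of
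dimension $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Lusin--Novikov theorem \cite[18.10]{Kechris}, there is a Borel partition
$X=\bigsqcup_{i\in\NN}X_i$ such that $f$ is injective on each $X_i$. The map sending
$x\in X_i$ to $(f(x),i)$ is a Borel injection, hence a Borel isomorphism onto a Borel subset
of $Y\times\NN$ \cite[15.2]{Kechris}. This space is finite--dimensional for the sum metric.
On the Borel set where $x\in X_i$, $\gamma x\in X_k$ and $f(\gamma x)=\varphi_j(f(x))$, the
element $\gamma$ acts by $(y,i)\mapsto(\varphi_j(y),k)$. This proves (1). For (2), refine
the partition so that each $f(X_i)$ lies in the domain of a chart, and compose with these
charts.
\end{proof}

\section{H\"older models of actions with a Bernoulli factor}

\noindent
In this section we fix a model $X\subseteq Y$ in a finite--dimensional space, a number
$0<\alpha\le1$ and a finite symmetric set $S\subseteq\Gamma$ whose elements are piecewise
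$\alpha$--H\"older.

\subsection{Nets with bounded branching}
The point of the next lemma is that the constant $C$ does not depend on the scale $r$.

\begin{lemma}\label{L:nets}
For every $\delta>0$ there are a compact set $K\subseteq X$ with $\mu(K)>1-\delta$ and an
integer $C$ with the following property. For every $0<r<1$ there exist a constant $c$,
finite sets $V_i$ and Borel maps $p_i:K\to V_i$, where $i\ge0$, such that:
\begin{enumerate}
\item the fibers of $p_i$ have diameter at most $2r$;
\item $\log_2|V_i|\le c\,\alpha^{-i}$;
\item for all $i\ge1$, $v\in V_i$ and $s\in S$, the set
$$
\Lambda(i,v,s):=\bigl\{p_{i-1}(sx)\;\big|\;x\in K,\ sx\in K,\ p_i(x)=v\bigr\}
$$
has at most $C$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Keep finitely many of the doubling sets covering $Y$ and, for each $s\in S$, finitely many
of the pieces on which $s$ is H\"older. By inner regularity we get a compact doubling set
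$K\subseteq X$ with $\mu(K)>1-\delta$ and constants $J,L$ such that, for each $s\in S$, the
set $K$ is a union of $J$ pieces on which $d(sx,sy)\le L\,d(x,y)^\alpha$. Put
$C:=J\cdot N(2L+2)$, where $N$ is an integer valued doubling function of $K$.

Given $r$, let $r_i:=r^{\alpha^{-i}}$. Then $r_i\le r$ and $r_i^\alpha=r_{i-1}$. Let $V_i$
be a maximal $r_i$--separated subset of $K$, and let $p_i(x)$ be its first point at distance
less than $r_i$ from $x$. This gives (1). The largest size of a $t$--separated subset of $K$
is at most $N(4)$ times the largest size of a $2t$--separated one. Hence
$\log_2|V_i|=O\bigl(1+\log(1/r_i)\bigr)$, which gives (2).

Finally, let $x,y\in K\cap s^{-1}K$ lie in the same piece for $s$ and satisfy
$p_i(x)=p_i(y)$. Then $d(sx,sy)\le L(2r_i)^\alpha\le 2Lr_{i-1}$, so that
$$
d\bigl(p_{i-1}(sx),p_{i-1}(sy)\bigr)\le(2L+2)\,r_{i-1}.
$$
Since $V_{i-1}$ is $r_{i-1}$--separated, each of the $J$ pieces contributes at most
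$N(2L+2)$ points to $\Lambda(i,v,s)$.
\end{proof}

\subsection{Growth of clusters}
For a Borel set $W\subseteq X$, a point $x\in W$ and $n\ge0$, we put
$$
F_n(x):=\bigl\{s_k\cdots s_1\;\big|\;0\le k\le n,\ s_j\in S\ \text{and}\
s_j\cdots s_1x\in W\ \text{for}\ 1\le j\le k\bigr\}\subseteq\Gamma .
$$
This is the ball of radius $n$ around $e$ in the graph with vertex set
$\{g\in\Gamma\mid gx\in W\}$ and edges $\{g,sg\}$. We estimate its size from above and from
below.

\begin{proposition}\label{P:upper}
Assume that $\Gamma$ is non--amenable and that the action has a non--trivial Bernoulli
factor. Then for every $\delta>0$ there are a Borel set $W$ with $\mu(W)>1-\delta$ and a
constant $c'$ such that
$$
\int_W|F_n(x)|\,d\mu(x)\le c'\alpha^{-n}\quad\text{for all }n\ge0.
$$
\end{proposition}

\begin{proof}
The Bernoulli factor provides a Borel function $\xi:X\to\{0,1\}$ such that the random
variables $x\mapsto\xi(gx)$, for $g\in\Gamma$, are independent and
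$\theta:=\max_a\mu(\xi=a)<1$. We make the following choices, in this order.
\begin{itemize}
\item Take $K$ and $C$ from Lemma \ref{L:nets}.
\item Take $\kappa>0$ with $(C+1)^{|S|}\,\theta^\kappa\le\frac12$.
\item Take a finite set $Q\subseteq\Gamma$ with $|QF|\ge\kappa|F|$ for all finite
$F\subseteq\Gamma$. By F\o lner's criterion some finite set expands all $F$ by a fixed
factor greater than one, and a high power of that set will do.
\item Put $\zeta(x):=\bigl(\xi(hx)\bigr)_{h\in Q}$. By Lusin's theorem, take a compact set
$W\subseteq K$ with $\mu(W)>1-\delta$ on which $\zeta$ is continuous.
\item Take $0<r<1$ such that $\zeta$ is constant on each subset of $W$ of diameter at most
$2r$. Let $c$, $V_i$ and $p_i$ be given by Lemma \ref{L:nets} for this $r$.
\end{itemize}
Thus for $y\in W$ and any $i$, the point $p_i(y)$ determines $\zeta(y)$. We fix an order on
$S$ and on each set $\Lambda(i,v,s)$.

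Fix $n$. For $x\in W$, we explore $F_n(x)$ by breadth--first search from $e$. An element $g$
at depth $k$ receives the \emph{label} $p_{n-k}(gx)$. The \emph{code} of $x$ begins with the
label $p_n(x)$ of $e$. Then, for each $g\in F_n(x)$ in the order of discovery and each
$s\in S$, we append one symbol. Let $k$ and $v$ be the depth and the label of $g$.
\begin{itemize}
\item If $k=n$, or $sg$ is already discovered, or $sgx\notin W$, the symbol is $0$.
\item Otherwise $sg$ is discovered at depth $k+1$. Its label lies in $\Lambda(n-k,v,s)$, and
the symbol is the position of the label in this set.
\end{itemize}
If $|F_n(x)|=m$, then the code lies in $V_n\times\{0,\dots,C\}^{m|S|}$.

Reading the code from left to right, one recovers the set $F=F_n(x)$ with all depths and
labels. Hence the code determines $\zeta(gx)$ for all $g\in F$, that is, $\xi(hx)$ for all
$h\in QF$. By independence, the points with a given code form a set of measure at most
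$\theta^{|QF|}\le\theta^{\kappa m}$. Therefore
$$
\mu\bigl\{x\in W\;\big|\;|F_n(x)|=m\bigr\}\le|V_n|\,(C+1)^{m|S|}\,\theta^{\kappa m}
\le|V_n|\,2^{-m}.
$$
With $m_0:=\lceil\log_2|V_n|\rceil$ we obtain
$$
\int_W|F_n|\,d\mu\le m_0+\sum_{m>m_0}(m-m_0)\,2^{m_0-m}=m_0+2\le(c+3)\,\alpha^{-n},
$$
as required.
\end{proof}

\begin{lemma}\label{L:lower}
Let $\nu$ be a symmetric probability measure on $S$, let $0<\delta<\frac12$, and let $W$ be
a Borel set with $\mu(W)>1-\delta$. Then for all even $n\ge2$ we have
$$
\int_W|F_n(x)|\,d\mu(x)\ge\Bigl(\frac{1-2\delta}{\rho(\nu)}\Bigr)^{2n}.
$$
\end{lemma}

\begin{proof}
Consider the operator
$(Pu)(x):=\sum_{s\in S,\ sx\in W}\nu(s)\,u(sx)$ on $L^2(W,\mu)$. It is self--adjoint, because
$\nu$ is symmetric and $\mu$ is invariant. We have
$$
\langle P1,1\rangle=\sum_{s\in S}\nu(s)\,\mu(W\cap s^{-1}W)\ge1-2\delta .
$$
The spectral measure of the function $1$ has total mass $\mu(W)\le1$. For even $n$, Jensen's
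inequality gives
$$
\langle P^n1,1\rangle\ge\mu(W)^{1-n}\langle P1,1\rangle^n\ge(1-2\delta)^n .
$$
On the other hand, $(P^n1)(x)$ is the probability that the random walk
$s_1x,\,s_2s_1x,\dots$ stays in $W$ for $n$ steps. In this event $s_n\cdots s_1\in F_n(x)$.
Hence
$$
(P^n1)(x)\le\nu^{*n}\bigl(F_n(x)\bigr)\le\|\nu^{*n}\|_{2}\,|F_n(x)|^{1/2}
\le\rho(\nu)^n\,|F_n(x)|^{1/2}.
$$
It remains to integrate over $W$ and to apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Non--existence of H\"older models}

\begin{theorem}\label{T:exponent}
Let $\Gamma$ be non--amenable and let $\Gamma\acts(X,\mu)$ have a non--trivial Bernoulli
factor. Let $\nu$ be a finitely supported symmetric probability measure on $\Gamma$. If all
elements of its support are piecewise $\alpha$--H\"older in a model of the action in a
finite--dimensional space, then $\alpha\le\rho(\nu)^2$.
\end{theorem}

\begin{proof}
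Let $S$ be the support of $\nu$ and $0<\delta<\frac12$. Applying Lemma \ref{L:lower} to the
set $W$ of Proposition \ref{P:upper}, we get
$(1-2\delta)^{2n}\rho(\nu)^{-2n}\le c'\alpha^{-n}$ for all even $n\ge 2$. Hence
$(1-2\delta)^2\alpha\le\rho(\nu)^2$. Now let $\delta\to0$.
\end{proof}

\begin{theorem}\label{T:main}
Let $\Gamma$ be a countable non--amenable group. A p.m.p.~action of $\Gamma$ with a
non--trivial Bernoulli factor admits no weak reduction to a H\"older relation. In
particular, it is not stably orbit equivalent to any $C^1$ relation, equipped with any
measure.
\end{theorem}

\begin{proof}
Otherwise Lemma \ref{L:model} gives a model in which all elements of $\Gamma$ are piecewise
$\alpha$--H\"older for one $\alpha>0$. By Kesten's criterion \cite{Kesten}, there is a
finitely supported symmetric $\nu$ with $\rho(\nu)<1$. Theorem \ref{T:exponent} applied to
$\nu^{*k}$ gives $\alpha\le\rho(\nu)^{2k}$ for all $k$, which is impossible.
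\end{proof}

\begin{corollary}\label{C:entropy}
Let $\Gamma\acts(X,\mu)$ be a free ergodic action of a non--amenable group which admits a
weak reduction to a H\"older relation. Then its Rokhlin entropy is zero. If $\Gamma$ is
sofic, its sofic entropy is non--positive for every sofic approximation.
\end{corollary}

\begin{proof}
By Seward's theorem \cite{Seward}, a free ergodic action of a countably infinite group with
positive Rokhlin entropy has a non--trivial Bernoulli factor. So the first claim follows
from Theorem \ref{T:main}. The second one holds because Rokhlin entropy bounds sofic entropy
from above; see \cite[Section 1]{BowenEx}.
\end{proof}

\begin{remark}
The converse is false. Bowen \cite{BowenZero} constructed, for every non--amenable group,
actions of zero Rokhlin entropy with non--trivial Bernoulli factors. Theorem \ref{T:main}
applies to them as well.
\end{remark}

\begin{example}\label{Ex:sharp}
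Neither the common exponent nor the finite dimension can be omitted from Definition
\ref{D:relations}. Let $\FF_2$ act on $X=\{0,1\}^{\FF_2}$ by
$(\gamma x)(g)=x(\gamma^{-1}g)$. List the elements $g_1,g_2,\dots$ of $\FF_2$ by increasing
length; the ball of radius $n$ has $2\cdot3^n-1$ elements. Embed $X$ into $\RR$ by
$\iota(x):=\sum_k2x(g_k)3^{-k}$.

Suppose that $x$ and $y$ first differ at $g_k$, which has length $n$. Then
$3^{-k}\le|\iota(x)-\iota(y)|\le3^{1-k}$ and $k\le2\cdot3^n$. If $\gamma$ has length $l$, then
$\gamma x$ and $\gamma y$ agree on all elements of length less than $n-l$. So they first
differ at an index $k'\ge2\cdot3^{n-l-1}\ge3^{-l-1}k$. Hence $\gamma$ is H\"older of exponent
$3^{-l-1}$ on $\iota(X)$.

If we define the distance of $x$ and $y$ to be $2^{-n}$ instead, then every $\gamma$ is
Lipschitz. This metric space is compact, but it is not finite--dimensional.
\end{example}

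\section{The dimension of a $C^1$ model}

\noindent
In this section the action is ergodic, $\mu$ is non--atomic, and $X\subseteq\RR^q\times\NN$
is a $C^1$ model \emph{of the smallest possible dimension}. Since $\mu$ has no atoms, we have
$q\ge1$.

\subsection{The derivative cocycle}
Two maps which agree on a set of positive $\mu$--measure could a priori have different
derivatives there. The minimality of $q$ rules this out.

\begin{lemma}\label{L:hyper}
Every $C^1$ hypersurface in $\RR^q\times\NN$ is $\mu$--null. If two $C^1$ maps agree on a
Borel set $Z$, then their derivatives agree $\mu$--almost everywhere on $Z$.
\end{lemma}

\begin{proof}
Let $H$ be a hypersurface with $\mu(H)>0$. Shrinking it, we may assume that
$H=\psi^{-1}\bigl((-1,1)^{q-1}\times\{0\}\bigr)$ for a $C^1$ chart $\psi$. Let $\psi'$
consist of the first $q-1$ components of $\psi$. By ergodicity, we may assume that every
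orbit meets $H$. Enumerate $\Gamma=\{\gamma_i\}$, let $i(x)$ be the least $i$ with
$\gamma_ix\in H$, and put
$$
b(x):=\bigl(\psi'(\gamma_{i(x)}x),\,i(x)\bigr)\in\RR^{q-1}\times\NN .
$$
The Borel map $b$ is injective. Fix $\gamma$, and consider the set of those $x$ for which
$i(x)=i$, $i(\gamma x)=k$, and $\gamma_ix$ lies in a given piece where
$\gamma_k\gamma\gamma_i^{-1}$ agrees with a $C^1$ map $\varphi$. On the image of this set
under $b$, the element $\gamma$ acts by
$$
(u,i)\longmapsto\bigl(\psi'\varphi\psi^{-1}(u,0),\,k\bigr).
$$
This map is $C^1$ on the open set where it is defined. Thus $b$ is a $C^1$ model of dimension
$q-1$, contradicting minimality.

By the implicit function theorem, the set where two $C^1$ maps agree while their derivatives
differ is covered by countably many hypersurfaces. This gives the second claim.
\end{proof}

If $\gamma$ agrees with $\varphi$ on a piece containing $x$, we put
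$D(\gamma,x):=D\varphi(x)$. By Lemma \ref{L:hyper} and the chain rule, this matrix is well
defined almost everywhere and satisfies
$$
D(\gamma\gamma',x)=D(\gamma,\gamma'x)\,D(\gamma',x),\qquad D(e,x)=1 .
$$
So $D$ is a cocycle with values in $\GL_q(\RR)$. After subdividing the pieces and discarding
a null set, we may assume that each $\varphi$ is a diffeomorphism between open sets.

\subsection{Conformal cocycles and almost invariant vectors}
We call $D$ \emph{conformal} if there is a Borel map $A:X\to\GL_q(\RR)$ such that
\begin{equation}\label{E:conformal}
A(\gamma x)\,D(\gamma,x)\,A(x)^{-1}\in\RR_{>0}\cdot\mathrm O(q)
\end{equation}
for all $\gamma$ and almost all $x$. Fix such a map $A$. For $x\in X$ and $t\in\RR$, consider
the ellipsoid
$$
B(x,t):=\bigl\{y\;\big|\;|A(x)(y-x)|\le e^{-t}\bigr\}
$$
in the copy of $\RR^q$ containing $x$, and put $m_x(t):=-\log\mu\bigl(B(x,t)\bigr)$. For
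almost every $x$ this function is finite, non--negative and non--decreasing.

The measure $\mu$ need not be doubling, so we shall average over scales. For a non--negative
measurable function $u$ on $\RR$ we write
$$
\mathsf M(u):=\limsup_{T\to\infty}\frac1T\int_T^{2T}u(t)\,dt .
$$
If $u$ is bounded, then translating $u$ does not change $\mathsf M(u)$.

\begin{lemma}\label{L:scales}
\begin{enumerate}
\item For almost every $x$ and all $a>0$, the function
$\Delta_{x,a}(t):=m_x(t+a)-m_x(t-a)$ satisfies $\mathsf M(\Delta_{x,a})\le4a(q+1)$.
\item Let $Z\subseteq X$ be Borel. For almost every $x\in Z$, the function
$\varepsilon_{x,Z}(t):=\mu\bigl(B(x,t)\setminus Z\bigr)/\mu\bigl(B(x,t)\bigr)$ satisfies
$\mathsf M(\varepsilon_{x,Z})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Inside a unit cube, the dyadic cubes of side $2^{-k}$ and measure less than
$2^{-k(q+1/2)}$ have total measure at most $2^{-k/2}$. By the Borel--Cantelli lemma, almost
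every $x$ lies in such a cube for only finitely many $k$. Hence $m_x(t)\le(q+1)t$ for large
$t$. The claim follows from
$$
\int_T^{2T}\Delta_{x,a}(t)\,dt=\int_{2T-a}^{2T+a}m_x(t)\,dt-\int_{T-a}^{T+a}m_x(t)\,dt
\le2a\,m_x(2T+a).
$$

(2) Choose $a>0$ with $\|A(x)^{\pm1}\|\le e^a$. The closed Euclidean ball $U_t$ with center
$x$ and radius $e^{a-t}$ satisfies $B(x,t)\subseteq U_t\subseteq B(x,t-2a)$. By the density
theorem for Radon measures \cite[Corollary 2.14]{Mattila}, for almost every $x\in Z$ the ratio
$\omega(t):=\mu(U_t\setminus Z)/\mu(U_t)$ tends to zero. We have
$\varepsilon_{x,Z}\le\min\{1,\,\omega\exp(\Delta_{x,2a})\}$, and so
$$
\varepsilon_{x,Z}\le e^R\omega+\Delta_{x,2a}/R\quad\text{for every }R>0 .
$$
Now (1) gives $\mathsf M(\varepsilon_{x,Z})\le8a(q+1)/R$, and we let $R\to\infty$.
\end{proof}

\begin{proposition}\label{P:gap}
If $D$ is conformal, then the diagonal representation of $\Gamma$ on the orthogonal
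complement $L^2_0(X\times X)$ of the constants has almost invariant unit vectors.
\end{proposition}

\begin{proof}
For a set $B$ of positive measure, let $\chi_B:=1_B/\mu(B)$. Note that
\begin{equation}\label{E:overlap}
\|\chi_B-\chi_{B'}\|_1=2\Bigl(1-\frac{\mu(B\cap B')}{\max\{\mu(B),\mu(B')\}}\Bigr).
\end{equation}
Fix $\gamma\in\Gamma$ and a piece $Z$ on which $\gamma$ agrees with a diffeomorphism
$\varphi$. For almost every $x\in Z$, the condition \eqref{E:conformal} holds and Lemma
\ref{L:scales} applies both to $(x,Z)$ and to $(\gamma x,\gamma Z)$. Fix such an $x$. Let
$e^{-\tau}$ be the scalar factor in \eqref{E:conformal}, and put
$$
B_t:=B(x,t),\qquad B_t':=\gamma^{-1}\bigl(B(\gamma x,t+\tau)\cap X\bigr).
$$

\smallskip
\noindent
\underline{Claim}. The function $t\mapsto\|\chi_{B_t}-\chi_{B'_t}\|_1$ has $\mathsf M=0$.

\smallskip
\noindent
As $y\to x$, we have
$|A(\gamma x)(\varphi(y)-\varphi(x))|=e^{-\tau}|A(x)(y-x)|\,(1+o(1))$. Hence for each $a>0$
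and all large $t$,
$$
B(x,t+a)\subseteq\varphi^{-1}\bigl(B(\gamma x,t+\tau)\bigr)\subseteq B(x,t-a).
$$
The middle set and $B'_t$ have the same intersection with $Z$. Put
$\varepsilon:=\varepsilon_{x,Z}(t+a)$ and
$\varepsilon':=\varepsilon_{\gamma x,\gamma Z}(t+\tau)$. Since $\gamma$ preserves $\mu$, we get
\begin{gather*}
\mu(B_t\cap B'_t)\ge\mu\bigl(B(x,t+a)\cap Z\bigr)=(1-\varepsilon)\,e^{-m_x(t+a)},\\
(1-\varepsilon')\,\mu(B'_t)=\mu(B'_t\cap Z)\le e^{-m_x(t-a)},\qquad
\mu(B_t)\le e^{-m_x(t-a)} .
\end{gather*}
By \eqref{E:overlap},
$$
\|\chi_{B_t}-\chi_{B'_t}\|_1\le2\bigl(1-(1-\varepsilon)(1-\varepsilon')e^{-\Delta_{x,a}(t)}\bigr)
\le2\bigl(\varepsilon+\varepsilon'+\Delta_{x,a}(t)\bigr).
$$
Lemma \ref{L:scales} bounds the value of $\mathsf M$ by $8a(q+1)$. As $a$ is arbitrary, the
claim follows.

\smallskip
Now define
$$
k_T(x,y):=\frac1T\int_T^{2T}\chi_{B(x,t)}(y)\,dt ,
$$
so that $\int k_T(x,y)\,d\mu(y)=1$. For $x$ as above we have
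$k_T(\gamma x,\gamma y)=\frac1T\int_{T-\tau}^{2T-\tau}\chi_{B'_t}(y)\,dt$. Therefore
$$
\int|k_T(\gamma x,\gamma y)-k_T(x,y)|\,d\mu(y)\le\frac{2|\tau|}T+
\frac1T\int_T^{2T}\|\chi_{B_t}-\chi_{B'_t}\|_1\,dt\longrightarrow0 .
$$
The left hand side is at most $2$, so $\|k_T\circ\gamma-k_T\|_1\to0$ by dominated convergence.
The unit vectors $\eta_T:=\sqrt{k_T}$ satisfy
$\|\eta_T\circ\gamma-\eta_T\|_2^2\le\|k_T\circ\gamma-k_T\|_1$, so they are almost invariant.
Finally, $\eta_T(x,\cdot)$ is supported in $B(x,T)$. As $\mu$ is non--atomic,
$$
\langle\eta_T,1\rangle\le\int\mu\bigl(B(x,T)\bigr)^{1/2}\,d\mu(x)\longrightarrow0 .
$$
The normalized projections of the $\eta_T$ to $L^2_0(X\times X)$ are the required vectors.
\end{proof}

\begin{theorem}\label{T:dimension}
Let $\Gamma\acts(X,\mu)$ be one of the following actions:
\begin{enumerate}
\item a weakly mixing action of a lattice $\Gamma\subset\SL_n(\RR)$ on a non--atomic space,
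where $n\ge3$;
\item the linear action $\SL_n(\ZZ)\acts\TT^n$ with Haar measure, where $n\ge2$.
\end{enumerate}
Then it admits no weak reduction to a $C^1$ relation of dimension less than $n$.
\end{theorem}

\begin{proof}
Otherwise, by Lemma \ref{L:model}, the least dimension $q$ of a $C^1$ model satisfies
$1\le q<n$. The derivative cocycle of such a model is conformal. For $n\ge3$ this follows from
Theorem \ref{T:Zimmer}, and for $n=2$ it is automatic since $q=1$. By Proposition
\ref{P:gap}, the space $L^2_0(X\times X)$ has almost invariant unit vectors.

In case (1), the group $\Gamma$ has property (T). So $L^2_0(X\times X)$ has a non--zero
invariant vector, which contradicts weak mixing.

In case (2), the Fourier transform identifies $L^2_0(X\times X)$ with the permutation
representation on $(\ZZ^n\times\ZZ^n)\setminus\{0\}$. All orbits in this set are infinite.
Hence the action is weakly mixing, and for $n\ge3$ we are in case (1). For $n=2$ all
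stabilizers are cyclic, so the representation is weakly contained in the regular one. It has
no almost invariant unit vectors, because $\SL_2(\ZZ)$ is not amenable.
\end{proof}

\section{Applications to foliations and von Neumann algebras}\label{S:appl}

\begin{corollary}
A countably infinite group is amenable if and only if each of its free ergodic p.m.p.~actions
is orbit equivalent to an action of some countable group by $C^1$ diffeomorphisms of a
manifold.
\end{corollary}

\begin{proof}
For an amenable group, each such action is orbit equivalent to an irrational rotation
\cite{OW}. For a non--amenable group, apply Theorem \ref{T:main} to a Bernoulli shift.
\end{proof}

A countable Borel equivalence relation is \emph{universal} if all countable Borel equivalence
relations are Borel reducible to it. Thomas \cite{Thomas} showed that free actions of countable
groups never generate a universal relation. In the smooth setting no freeness is needed. Let
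$E_T$ be the orbit relation on the free part of $\{0,1\}^{\FF_2}$. It is the universal treeable
relation \cite{JKL}.

\begin{corollary}
\begin{enumerate}
\item The relation $E_T$ is not Borel reducible to a H\"older relation, nor to the leaf
relation of a $C^1$ foliation. In particular, no countable group of $C^1$ diffeomorphisms or
locally Lipschitz homeomorphisms of a manifold has a universal orbit relation.
\item For every $n\ge2$, some closed manifold carries a real analytic foliation of codimension
$n$ whose leaf relation is not Borel reducible to that of any $C^1$ foliation of smaller
codimension.
\end{enumerate}
\end{corollary}

\begin{proof}
The free part of $\{0,1\}^{\FF_2}$ is conull for the uniform Bernoulli measure. So (1) follows
from Theorem \ref{T:main} and Example \ref{Ex:foliation}. For (2), choose a surjection from the
fundamental group of a closed surface onto $\SL_n(\ZZ)$ and take the associated flat
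$\TT^n$--bundle. Its horizontal leaves meet a fiber in the orbits of $\SL_n(\ZZ)$. Now apply
Theorem \ref{T:dimension}.
\end{proof}

For a countable Borel equivalence relation $E$ with a quasi--invariant $\sigma$--finite measure
$\lambda$, let $L(E,\lambda)$ be its von Neumann algebra \cite{FM}.

\begin{corollary}
Let $M=L^\infty(\{0,1\}^{\FF_2})\rtimes\FF_2$ be the group factor of $(\ZZ/2\ZZ)\wr\FF_2$. If
$E$ is a H\"older relation, then $M\,\bar\otimes\,\mathcal B(\ell^2)$ and
$L(E,\lambda)\,\bar\otimes\,\mathcal B(\ell^2)$ are not isomorphic for any $\lambda$.
\end{corollary}

\begin{proof}
Suppose that they are. The product of $E$ with the full relation on $\NN$ is again a H\"older
relation, so we may assume that $L(E,\lambda)\cong M\,\bar\otimes\,\mathcal B(\ell^2)$. This is
a factor of type $\mathrm{II}_\infty$. By \cite{FM}, its trace comes from an infinite
non--atomic invariant measure equivalent to $\lambda$. Cutting by a Borel set $B$ of suitable
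finite measure gives $L(E|_B,\lambda)\cong M$.

By Popa and Vaes \cite{PV}, all Cartan subalgebras of the crossed product of a free ergodic
p.m.p.~action of $\FF_2$ are unitarily conjugate. So we may assume that the isomorphism maps
$L^\infty(B)$ onto $L^\infty(\{0,1\}^{\FF_2})$. By \cite{FM}, the relation $E|_B$ is then orbit
equivalent to the Bernoulli shift. This contradicts Theorem \ref{T:main}.
\end{proof}

\section{Appendix: low--dimensional cocycles of higher rank lattices}

\noindent
The following consequence of Zimmer's theory is well known. It is often stated for bounded or
integrable cocycles, whereas our derivative cocycle is only measurable. We therefore include
the derivation.

\begin{theorem}\label{T:Zimmer}
Let $n\ge3$ and $q<n$. Let a lattice $\Gamma\subset\SL_n(\RR)$ act ergodically on $(X,\mu)$,
preserving $\mu$. Then every measurable cocycle $\Gamma\times X\to\GL_q(\RR)$ is cohomologous to
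a cocycle with values in $\mathrm O(q)$.
\end{theorem}

\begin{proof}
We use three facts on measurable cocycles over ergodic p.m.p.~actions of $\Gamma$.
\begin{itemize}
\item Up to conjugacy, there is a smallest real algebraic subgroup $H$ into which the cocycle
is cohomologous, its \emph{algebraic hull}. Over a suitable finite ergodic extension of $X$,
the hull becomes the Zariski identity component $H^0$; see \cite[Section 9.2]{ZimmerBook}.
\item If the hull of a cocycle is a non--compact, Zariski connected, adjoint $\RR$--simple
group $G$, then there is a surjective rational homomorphism $\SL_n\to G$ defined over $\RR$;
see \cite[Theorems 5.2.5 and 9.4.14]{ZimmerBook}.
\item Since $\Gamma$ has property (T), a cocycle into an amenable locally compact second
countable group is cohomologous into a compact subgroup; see
\cite[Theorem 9.1.1]{ZimmerBook}.
\end{itemize}
Let $H\subseteq\GL_q(\RR)$ be the hull of the given cocycle. If $H$ is not amenable, then $H^0$
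has a quotient $G$ as in the second statement. Over the finite extension, the projected cocycle
has hull $G$. Hence
$$
n^2-1=\dim G\le\dim H\le q^2\le(n-1)^2,
$$
which is false. So $H$ is amenable, and the cocycle is cohomologous into a compact subgroup of
$\GL_q(\RR)$. Every such subgroup is conjugate to a subgroup of $\mathrm O(q)$.
\end{proof}

\end{document}
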